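# Topological surfaces and the maximum principle.

Claude

*Autonomous unpublished manuscript*

**Abstract:** A continuous light map from a topological surface into $\mathbf R^n$ that satisfies the maximum principle of surfaces of mean curvature at most $h$ is, after a change of parameter, a conformal branched immersion of mean curvature at most $h$. No area bound or graph structure is assumed, and the codimension is arbitrary. The theorems of Stoïlow and Hartogs on holomorphic curves then extend to almost complex manifolds, as does Shcherbina's theorem on pluripolar graphs in real dimension 4.

A.M.S. Classification: 53A10, 35D40, 32Q65, 32U05

**INTRODUCTION.** Minimal surfaces and holomorphic curves obey maximum principles that make sense for arbitrary closed sets. It is an old problem to decide when such a principle forces a set to be a minimal surface or a curve. Some hypothesis is needed, as Wermer's sets without analytic discs show [We].

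In complex analysis the classical hypothesis is that the set be a continuous graph. This goes back to Hartogs [Ha], and [P-S] and [V] treat higher codimension. Shcherbina [Sh] proved that continuous functions with pluripolar graphs are holomorphic. These proofs use holomorphic projections, which an almost complex manifold usually lacks. For almost complex 4-manifolds, Rosay [Ro] showed that pluripolar surfaces of class $\mathcal C^{3,\alpha}$ are $J$-holomorphic.

In Riemannian geometry the corresponding objects are White's $(m,h)$ sets [Wh]. Savin [Sav] proved that continuous $(m,0)$ graphs close to a plane are smooth, and Santilli [San] asked whether Allard's regularity theorem extends to $(m,h)$ sets. Dimler [D] recently proved that Lipschitz $(2,0)$ graphs are analytic. Pigati and Rivière [P-R] treat parametrized surfaces, starting from a conformal $W^{1,2}$ map and stationarity.

We show that in dimension two the topology is enough: *a topological surface that satisfies the maximum principle is a branched immersed surface of bounded mean curvature.*

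Part 0 describes the simplest case and the idea of the proof.

Part I collects the basic tools.

Part II gives a regularity criterion, by an adaptation of Savin's improvement of flatness.

Part III shows that near a singular point, at every scale, some linear function has a saddle.

Part IV counts these saddles and bounds the dimension of the singular set.

Part V removes the singular set.

Part VI treats almost complex manifolds (Theorems 2 and 3). Two lemmas in plane topology are left to an Appendix.

A continuous map is *light* if it is constant on no continuum with more than one point. We write ${\rm tr}_2$ for the sum of the two smallest eigenvalues.

**Definition.** *Let $\Sigma$ be a topological surface without boundary, and $h\ge0$. A continuous map $F:\Sigma\to\mathbf R^n$ satisfies $(M_h)$ if*
$${\rm tr}_2D^2\varphi\le h|\nabla\varphi|\quad\text{at }F(p)$$
*whenever $\varphi$ is $\mathcal C^2$ near $F(p)$ and $\varphi\circ F$ has a local maximum at $p$. A function with ${\rm tr}_2D^2\varphi>h|\nabla\varphi|$ is called a barrier.*

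For an inclusion map, this is White's definition of a $(2,h)$ set.

**Theorem 1.** *A light map $F$ satisfies $(M_h)$ if and only if $\Sigma$ has a conformal structure in which $F$ is weakly conformal, of class $W^{2,q}_{loc}$ for all $q<\infty$, and*
$$|\Delta F|\le\tfrac h2|\nabla F|^2 .$$
*The zeros of $dF$ are then isolated. For $h=0$, $F$ is a branched minimal immersion.*

The "if" part is immediate: for a barrier $\varphi$, the function $\varphi\circ F$ is subharmonic and nowhere locally constant. Parts I to V prove the converse.

## 0. The plane, and a count of saddles.

Nothing in this part is used later. An open map into $\mathbf R^2$ satisfies $(M_0)$. So for $n=2$, Theorem 1 gives Stoïlow's theorem that light open maps are holomorphic in suitable coordinates (see [L-P]).

At the branch point of $w=\zeta^2$, the function ${\rm Re}\,w$ has a saddle. By the maximum principle, each saddle creates one more ridge that runs to the boundary. This way of counting is Radó's (see [H-M-W]).

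Suppose that the singular set is covered economically by small balls, each containing a saddle. We get about as many long, separated ridges as there are balls. Smooth regions carry few ridges, so most ridges must run along the singular set. Each of them then uses up many balls, which is impossible unless the singular set is very small.

## I. Preliminaries.

The theorem is local. We call $F$ *admissible* if it is light and satisfies $(M_h)$, with
$$\Sigma\text{ homeomorphic to }\mathbf R^2,\qquad n\ge3,\qquad h>0,\qquad h\,{\rm diam}\,F(\Sigma)\le1.$$
This is preserved when $(F,h)$ is replaced by $(F/r,hr)$. For a function $\varphi$ on $\mathbf R^n$ we write $\varphi(p)$ for $\varphi(F(p))$. The letter $\ell$ denotes a linear form of norm 1.

Let $d(p,q)$ be the infimum of ${\rm diam}\,F(\gamma)$ over paths $\gamma$ from $p$ to $q$. This is a distance that defines the topology of $\Sigma$. Otherwise, paths from $p$ to the boundary of a compact neighborhood would accumulate on a continuum where $F$ is constant. The $d$-diameter of a path is the diameter of its image. Open $d$-balls are denoted by $D(p,r)$ and Euclidean balls by $B(\xi,r)$.

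**Lemma 1.** *Let $\Omega\subset\Sigma$ be open and relatively compact, $p\in\Omega$, and $hr\le1$.*

*(a) If $\varphi$ is a barrier near $F(\overline\Omega)$ and $t<\varphi(p)$, a path in $\overline\Omega\cap\{\varphi>t\}$ joins $p$ to $\partial\Omega$.*

*(b) If $F(\Omega)\subset B(\xi,r)$, a path in $\overline\Omega\cap\{\ell>\ell(p)-2hr^2\}$ joins $p$ to $\partial\Omega$.*

*(c) If $Q\subset\Sigma$ is a closed disc with $F(\partial Q)\subset B(\xi,r)$, then $F(Q)\subset B(\xi,r)$ and $\max_Q\ell\le\max_{\partial Q}\ell+hr^2$. Hence the components of $F^{-1}(B(\xi,r))$ are homeomorphic to the plane.*

**Proof.** Consider the component of $\Omega\cap\{\varphi>t\}$ that contains $p$. The maximum of $\varphi$ on its closure is attained on $\partial\Omega$, and local path connectedness gives (a). For (b) and (c) use the barriers $|y-\xi|^2$ and $\ell+h|y-\xi|^2$. Q.E.D.

A *chart of radius $r$ at $p$* is an open neighborhood $U$ of $p$ that $F$ maps homeomorphically onto a graph $\{z=g(x),\ |x|<r\}$. Here $(x,z)\in\mathbf R^2\times\mathbf R^{n-2}$ are orthonormal coordinates centered at $F(p)$, and we require
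$$|Dg|\le\tfrac1{10},\qquad|Dg(x)-Dg(x')|\le\tfrac1{10}\big(|x-x'|/r\big)^{1/2}.$$
Then $D(p,r)\subset U$. Let $\rho(p)$ be the supremum of the radii of charts at $p$, or $0$ if there is none. The function $\rho$ is 1-Lipschitz for $d$. Note that two local inverses of $x$ given by charts that agree at one point agree on every connected common domain containing that point.

**Lemma 2.** *In a chart, $g\in W^{2,q}_{loc}$ for all $q<\infty$, with interior bounds depending only on $n,q,r$ and an upper bound for $h$. The mean curvature vector satisfies $|H|\le h$ almost everywhere.*

**Proof.** Let $\mathcal L=a^{ij}\partial_i\partial_j$, where $(a^{ij})$ is the inverse of the induced metric. Suppose that $g^m-v$ has a local maximum at $x_0$, where $g^m$ is a component of $g$ and $v\in\mathcal C^2$. Let $T$ be the affine tangent plane there. For all $K,\epsilon>0$, the function
$$z_m-v(x)+K\,{\rm dist}(\cdot,T)^2-\epsilon|x-x_0|^2$$
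has a local maximum along $F$. Apply $(M_h)$, then let $K\to\infty$ and $\epsilon\to0$. We get $\mathcal Lv(x_0)\ge-2h$. At a local minimum, $\mathcal Lv(x_0)\le2h$.

On a smaller disc solve $\lambda v-\mathcal Lv=\lambda g^m$, with $v=g^m$ on the boundary ([G-T], Theorem 6.13). The two inequalities give $|\mathcal Lv|=\lambda|v-g^m|\le2h$. Now let $\lambda\to\infty$ in the interior $W^{2,q}$ estimate ([G-T], Theorem 9.11).

Almost everywhere $g$ has a second order expansion. There the same test, in coordinates adapted to $T$, gives $|H|\le h$. Q.E.D.

## II. Flat squares.

Consider admissible maps $F_k$ with $h_k\to0$, and relatively compact open sets $\Omega_k$ whose images lie in a fixed ball. Let $w_k=z-A_k(x)$, with $A_k$ affine and $A_k\to0$. Let $L_k$ be affine functions with $h_k|\nabla L_k|\to0$.

If $\Delta\psi>0$ on a compact plane set and $K\ge\sup|D^2\psi|$, then for $k$ large
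$$L_k+\psi(x)+K|w_k|^2\tag{E1}$$
is a barrier over that set, within the fixed ball. Indeed ${\rm tr}_2$ of its Hessian tends to $\Delta\psi$.

**Lemma 3.** *For $0<\eta<1$ there is $\kappa>0$ with the following property. Let $V$ be the $\eta l$-neighborhood of a plane segment $[x',x'']$ of length $l$. Let $p_k\in\Omega_k$, with $x(p_k)\to x'$ and $\liminf L_k(p_k)\ge-\kappa$. Assume that for every $K$*
$$\limsup_k\ \sup_{\Omega_k\cap\{x\in V\}}\big(L_k+K|w_k|^2\big)\le\kappa.$$
*Then for some $K$ and all large $k$ there is a path from $p_k$ in $\overline\Omega_k$ on which $x\in V$ and $L_k+K|w_k|^2\ge-1$. It ends on $\partial\Omega_k$ or at a point where $|x-x''|<\eta l$.*

**Proof.** Take the segment $[0,1]\times\{0\}$ and the rectangle $[-\frac\eta2,1]\times[-\frac\eta2,\frac\eta2]$. The harmonic function $\sinh(\pi x_1/\eta+\pi/2)\cos(\pi x_2/\eta)$ is positive at $0$ and vanishes on three sides. Subtract a small constant, add a smaller multiple of $|x|^2$, and normalize. We get $\psi\le1$ with $\Delta\psi>0$, $\psi(0)>2\kappa$, and $\psi<-2\kappa$ on these three sides. For another segment, compose $\psi$ with a similarity.

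Apply Lemma 1(a) to (E1), with $t=0$, on the part of $\Omega_k$ over the open rectangle. Q.E.D.

In particular, if $w_k\to0$ uniformly we may take $L_k=0$. We say then that we *follow* the segment.

**Proposition 1.** *There is $\epsilon_0>0$ with the following property. Let $h\le\epsilon_0$. Let $Q\subset\Sigma$ be a closed disc whose boundary consists of four consecutive arcs, with images within $\epsilon_0$ of the four consecutive sides of $[-1,1]^2\times\{0\}$. Then $Q$ contains a point $p$ with $x(p)=0$ and $\rho(p)\ge\frac14$.*

**Proof.** By Lemma 1(c), $F(Q)\subset B(0,2)$ and $|z|\le5\epsilon_0$ on $Q$. By degree, $x(Q)$ contains $[-\frac34,\frac34]^2$. We consider squares $S(x_0,r)=x_0+[-r,r]^2$ inside this one.

A *horizontal crossing* of $S(x_0,r)$ is a path in $Q$ whose projection stays in $x_0+[-r,r]\times[-\frac r2,\frac r2]$ and joins the two short sides. Vertical crossings are defined likewise. The square is *good* if every horizontal crossing meets every vertical crossing.

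(1) If $\epsilon_0$ is small, $S(x_0,\frac12)$ is good for $|x_0|\le\frac14$. To see this, argue along a sequence with $\epsilon_0\to0$. Prolong a horizontal crossing at both ends by following outward horizontal rays up to $\partial Q$, and prolong a vertical crossing in the same way. The prolonged paths join opposite sides of $Q$, so they meet. Their projections show that the added pieces contain no point of intersection.

(2) There are constants $\theta\in(0,\frac18)$, $\epsilon_1$ and $C$ with the following property. Suppose that $S(x_0,r)$ is good and that over it
$$|z-A(x)|\le\epsilon r,\qquad\text{with }A\text{ affine},\quad|DA|\le\epsilon_1,\quad\epsilon\le\epsilon_1,\quad hr\le\epsilon_1\epsilon.$$
Then:

- each point of $Q$ over $x_0$ lies on a horizontal and on a vertical crossing of $S(x_0,r)$;
- $S(x_0,\theta r)$ is good;
- over $S(x_0,\theta r)$ we have $|z-A'(x)|\le\theta^{3/2}\epsilon r$, where $A'$ is affine and $|A'-A|\le C\epsilon r$ on $S(x_0,r)$.

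It is enough to prove this along a subsequence of any sequence with $\epsilon_1\to0$. Normalize so that $x_0=0$, $r=1$, $A_k(0)=0$, and let $\Omega_k$ be the part of $Q_k$ over the open square. Following segments gives the first assertion. Prolonging crossings as in (1) shows that each fixed square $S(x_*,t)$, with $|x_*|<\frac14$ and $t\le\frac14$, is good for $k$ large.

We may assume that the sets $\{(x,w_k/\epsilon_k)\}$ converge in the Hausdorff sense. Let $u_k$ be a component of $w_k/\epsilon_k$. Let $u^+(x)$ and $u^-(x)$ be its largest and smallest limit values over $x$. By (E1) with $L_k=u_k$, the function $u^++\psi$ has no strict local maximum where $\Delta\psi>0$. So $u^+$ is subharmonic, and similarly $u^-$ is superharmonic.

Suppose that $u^+(x_*)-u^-(x_*)=3\omega>0$, with $|x_*|<\frac14$. By upper semicontinuity, Lemma 3 with $\eta=\frac18$ applies to $L_k=(u_k-u^+(x_*))/\omega$ on all short enough segments from $x_*$. For $t$ small this gives a horizontal crossing of $S(x_*,t)$ on which $u_k\ge u^+(x_*)-\omega-o(1)$. In the same way there is a vertical crossing on which $u_k\le u^-(x_*)+\omega+o(1)$. These crossings are disjoint, although the square is good.

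So over $|x|<\frac14$ the limit is the graph of a harmonic map bounded by 1. Its Taylor expansion gives the third assertion, with a universal $\theta$.

(3) For $|x_0|\le\frac14$, iterate (2), starting from $r=\frac12$, $A=0$ and $\epsilon=10\epsilon_0/\epsilon_1$. The slopes stay $O(\epsilon)$. It follows that $z=g(x)$ on $Q\cap\{|x|\le\frac14\}$, with $\|g\|_{\mathcal C^{1,1/2}}\le C\epsilon$.

If $p,p'$ lie over $x_0$, a horizontal crossing through $p$ meets a vertical crossing through $p'$ at every scale $\theta^j/2$. Hence $d(p,p')=0$. Thus $Q\cap\{|x|<\frac14\}$ is a chart. Q.E.D.

## III. Saddles near singular points.

A *saddle of depth $s>0$* for $\ell$ is a pair of paths $\alpha,\beta$ in $\Sigma$, with odd intersection number, such that
$$\ell\ge\max_\beta\ell+s\ \text{ at both ends of }\alpha,\qquad\ell\le\min_\alpha\ell-s\ \text{ at both ends of }\beta.$$
The intersection number modulo 2 is defined because the ends of each path lie off the other.

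**Lemma 4.** *Let $h_k\to0$ and $\rho(p_k)\to r\in(0,\infty)$. Assume that for some $c>0$ and every $s>0$, the ball $D(p_k,c)$ contains no saddle of depth $s$ for $k$ large. Then along a subsequence there are charts at $p_k$, with fixed axis directions and radii tending to $r$, such that $g_k\to0$ in $\mathcal C^1$. These charts contain points $y_k$ with $\rho(y_k)\to0$.*

**Proof.** By Lemma 2, charts of radii tending to $r$ subconverge in $\mathcal C^{1,1/2}_{loc}$ to a minimal graph, which is analytic. If its second fundamental form were nonzero at a point near the center, a normal linear form would have a nondegenerate saddle point there. That would give saddles of fixed depth in $D(p_k,c)$. So the limit is flat, and we take its plane as the $x$-plane.

Suppose that $\rho>c'>0$ on the resulting charts. Choose finitely many points of the limit disc such that the discs of radius $c'/2$ about them cover $\{|x|\le r+c'/4\}$. The charts of radius $c'$ at the corresponding points subconverge to minimal graphs, which lie in the same plane by analyticity. They patch together into charts of radius $r+c'/4$ at $p_k$, a contradiction. Q.E.D.

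**Proposition 2.** *There is $\Lambda=\Lambda(n)\ge2$ such that, if $\rho(q)\le r$, $hr\le1/\Lambda$ and $D(q,\Lambda r)$ is relatively compact, then this ball contains a saddle of depth $r/\Lambda$.*

**Proof.** An *$(m,\Lambda)$-configuration* consists of an admissible map, a point $q$ with $F(q)=0$ and $\rho(q)\le1$, a linear form $L$, and an $m$-dimensional subspace $P$. We require that $D(q,\Lambda)$ be relatively compact and contain no saddle of depth $1/\Lambda$, and that
$$h(1+|L|)\le\frac1\Lambda,\qquad L+\Lambda\,{\rm dist}(\cdot,P)\le\frac1\Lambda\ \text{ on }D(q,\Lambda).\tag{E2}$$
We show by induction on $m\ge2$ that there is none for $\Lambda$ large. The case $m=n$, $L=0$ is the Proposition.

Suppose that we have $(m,k)$-configurations for all $k$, with $P=\mathbf R^m$. A sequence $p_k$ is *on the face* if $d(p_k,q_k)$ is bounded and $L_k(p_k)\to0$. Then ${\rm dist}(F_k(p_k),P)\to0$.

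**1. The case $m=2$.** A *lift* of a path $\sigma$ in $P$ is a sequence of paths $\gamma_k$, at bounded distance from $q_k$, on which $F_k\to\sigma$ and $L_k\to0$ uniformly in the parameter.

*Polygonal paths can be lifted*, starting from any sequence $p_k$ on the face whose images tend to the initial point. For a segment of length $l$, apply Lemma 3 on $D(p_k,2l)$, with $w_k=z$, with $L_k/\eta$ in place of $L_k$, and with $\eta<\frac14$. By (E2), $z\to0$ and $L_k\ge-2\eta$ on the path obtained. That path has diameter less than $2l$, so it ends near the end of the segment. Let $\eta\to0$ slowly. Doing this on finer and finer subdivisions, with a diagonal argument, gives convergence uniform in the parameter.

*The two ends of a lift of a closed convex polygon, starting at a vertex, are joined by a lift of the constant path.* Choose affine orthonormal coordinates in $P$ in which this vertex is $0$ and the rest of the polygon lies in $\{x_1>0,\ |x|\le t\}$.

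Let $o$ be the point of the lift corresponding to a rightmost vertex. Let $\pi_1,\pi_2$ be the two parts of the lift issuing from $o$. Let $\pi_3$ be a lift from $o$ of the horizontal segment to the line $x_1=2t$. From the end of $\pi_i$, lift the segments to $(c_i,3t)$ and to $(c_i,-3t)$, where $(c_1,c_2,c_3)=(0,-t,2t)$. Call these lifts $\tau_i$ and $\beta_i$.

If $\tau_i\cup\beta_i$ missed $\pi_j\cup\tau_j\cup\beta_j$ for all $i\ne j$, Lemma A1 would give a saddle of depth $t$ for $x_2$. So for $k$ large there is an intersection. The limit picture allows one only for $\{i,j\}=\{1,2\}$, at parameters tending to those of the vertex $0$. This gives the required connection.

Now let $v,v'$ be adjacent corners of $[-8,8]^2$. From $q_k$, lift $[0,v]$ and then the boundary of the square, and close up the loop. Replace its four sides by arcs. Shorten two opposite arcs so that they meet the other two only at their ends. This yields a Jordan curve, which bounds a disc $Q_k$.

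Proposition 1, rescaled, gives $p_k\in Q_k$ with $x(p_k)=0$ and $\rho(p_k)\ge2$. By Lemma 1(c), $F_k(Q_k)\subset B(0,12)$ and
$$L_k(p_k)\ge\min_{\partial Q_k}L_k-144\,h_k|L_k|.$$
So $p_k$ is on the face.

A lift of $[0,2v']$ from $p_k$ must meet $\partial Q_k$, at points whose images tend to $v'$. We thus obtain a lift of the closed triangle $0,v,v',0$ that goes from $q_k$ to $p_k$. Hence $d(p_k,q_k)\to0$, which contradicts $\rho(q_k)\le1$.

**2. The case $m\ge3$.** Assume that there is no $(m-1,\Lambda_0)$-configuration, and set $c_0=1/(4\Lambda_0^2)$. Let $\ell$ depend only on the first three coordinates. Let $p_k$ be on the face.

(i) *If $\rho(p_k)\le1$, there is $p'_k\in D(p_k,\Lambda_0)$ on the face with $\ell(p'_k)\ge\ell(p_k)+c_0$.*

Otherwise there is $\eta>0$ such that, along a subsequence, $\ell-\ell(p_k)<c_0$ at all points of $D(p_k,\Lambda_0)$ where $L_k\ge-\eta$. Move the origin to $F_k(p_k)$ and set $L'=\mu L_k+\Lambda_0\ell$, with $\mu$ a large constant. On $D(p_k,\Lambda_0)$,
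$$L'+\Lambda_0\,{\rm dist}(\cdot,P\cap\ker\ell)\le(\mu-1)L_k+2\Lambda_0\max(\ell,0)+o(1).$$
At the points just mentioned, the right side is at most $1/(2\Lambda_0)+o(1)$. At the others it is negative, by the choice of $\mu$. This gives an $(m-1,\Lambda_0)$-configuration, which is excluded.

(ii) *In all cases, along a subsequence, one can go from $p_k$ to another sequence on the face and gain at least $c_0-o(1)$ in $\ell$. The connecting paths have bounded diameter, and $\ell\ge\ell(p_k)-\Lambda_0-o(1)$ on them.*

By (i) we may assume $\rho(p_k)>1$. The numbers $\rho(p_k)$ are bounded, so Lemma 4 gives charts converging to a disc in a plane $\Pi$. On these charts, $1/k-L_k$ is nonnegative and tends to $0$ at the center. Its Laplace–Beltrami Laplacian is bounded by $h_k|L_k|\to0$. By Harnack's inequality ([G-T], Theorems 8.17 and 8.18), $L_k\to0$ locally uniformly. So we may move in the charts and stay on the face.

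If $\ell$ is constant on $\Pi$, move radially toward $y_k$, stop at distance $\frac12$ from it, and apply (i). Otherwise move a distance $\frac12$ in the direction of steepest ascent, and repeat. The plane $\Pi$ stays the same. After finitely many steps either we have gained $c_0$, or $\rho\le1$ and (i) applies.

Now iterate (ii) from $q_k$, and use the compactness of the sphere $S^2$ of forms $\ell$. We find $R$ such that, for $k$ large, every $\ell\in S^2$ admits a path from $q_k$ in $D(q_k,R)$ on which $\ell>-\Lambda_0-2$ and at whose end $\ell>\Lambda_0+4$.

By Lemma 1(c), there is a closed disc $Q$ with image in $B(0,R+1)$ whose interior contains $D(q_k,R)$. Let $T_\ell$ be the set of points of $\partial Q\cap\{\ell>\Lambda_0+3\}$ that can be joined to $q_k$ in $Q\cap\{\ell>-\Lambda_0-2\}$. It is nonempty by Lemma 1(b).

By Lemma A2, for some $\ell$, two points of $T_\ell$ separate two points of $T_{-\ell}$ on $\partial Q$. The corresponding paths form a saddle of depth 1, a contradiction. Q.E.D.

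## IV. Counting.

For a compact set $E\subset\Sigma$, let $E^t$ be its closed $t$-neighborhood. Let $N(r,E)$ be the largest number of points of $E$ at mutual distances at least $r$. Set
$$W(r,E)=N\big(r/10,\ E\cap\{\rho\le r\}\big).$$
The constants $c,C$ depend only on $n$.

**Proposition 3.** *For $r$ small, $W(r,E)\le C_E\,r^{-3/4}$.*

The proof takes four steps.

**1. Gates.** Many flat sheets may be attached to the same small set, as on a helicoid, and their saddles then overlap. We count such a group as one object.

Fix $\ell$ and $s>0$. A *gate of order $m$* consists of two intersecting compact path connected sets $G^+,G^-$ and two levels $a\le b$, such that $\ell\ge a$ on $G^+$ and $\ell\le b$ on $G^-$. It has finitely many *summits* in $G^+\cap\{\ell\ge b+3s\}$ and finitely many *pits* in $G^-\cap\{\ell\le a-3s\}$, and it satisfies:

(G) *Let $Q$ be a closed disc containing the gate in its interior. Join each pit to $\partial Q$ by a path in $Q\cap\{\ell<a\}$. When $G^-$ and these paths are removed from $Q$, the summits lie in at least $m+1$ components.*

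A saddle of depth $3s$ is a gate of order 1, with $G^+=\alpha$ and $G^-=\beta$. Indeed the prolonged $\beta$ has its ends on $\partial Q$, so it has even intersection number with any closed curve in $Q$ that avoids those ends.

**Lemma 5.** *If $hr\le c$ and $E^{10r}$ is compact, there are disjoint gates of total order at least $c\,W(r,E)$, with the same $\ell$, the same $s=cr$ and the same $b-a$. Each has diameter at most $3r$ and lies within $2r$ of $E\cap\{\rho\le r\}$.*

**Proof.** Set $c_1=1/(40\Lambda)$ and $\eta=c_1/(200\Lambda)$. Fix a sufficiently dense finite set of orthonormal frames. For some $\epsilon>0$, each point $p\in E$ with $\rho(p)\le r$ is of one of two types:

(a) $D(p,r/40)$ contains a saddle of depth $\epsilon r$.

(b) There is a chart at $p$, in one of the fixed frames and of radius between $c_1r/2$ and $r$, containing a point $y$ over the positive $x_1$-axis with $\rho(y)\le\eta r$.

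Indeed, take a sequence of counterexamples with $r=1$ and $h,\epsilon\to0$. Proposition 2 gives $\rho(p_k)\ge c_1$. Lemma 4, with a slight change of frame and of radius, then gives (b).

Take $W(r,E)$ such points at mutual distances at least $r/10$. If half of them are of type (a), their saddles are disjoint and we use these.

Otherwise keep a fixed proportion of the points of type (b), so that the frames agree, and so that the $F(p)$, and also the $F(y)$, agree within $\eta r$ modulo $10r\mathbf Z^n$. The points then fall into clusters that are far apart, and we treat one cluster. Its charts $U_i$ are disjoint: two that met would agree over the intersection of their base discs, and their centers would be less than $r/10$ apart.

All the $F(y_i)$ lie within $\eta r$ of one point, which we take as origin. Put $\lambda=2\Lambda\eta r$, and consider the box $\{|x_1|<\lambda,\ |x_2|<\lambda,\ |z|<\lambda\}$. Let $O$ be a component of its preimage that contains $k\ge1$ of the $y_i$.

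If $k\le3$, use the saddle in $D(y_i,\Lambda\eta r)\subset O$ given by Proposition 2.

If $k\ge4$, fix $o\in O$. Let $\pi_i$ go from $o$ to $y_i$ in $O$, and then to $p_i$ along the $x_1$-axis of $U_i$. The part of this last segment inside the box is connected, so it lies in $O$. Let $\tau_i$ and $\beta_i$ go from $p_i$ up and down the $x_2$-axis of $U_i$, to heights $\pm c_1r/4$ relative to $p_i$. They miss the box. Set
$$G^+=\bigcup(\pi_i\cup\tau_i),\qquad G^-=\bigcup(\pi_i\cup\beta_i),\qquad\ell=x_2,\qquad b=-a=\lambda.$$
The summits and pits are the far ends of the $\tau_i$ and $\beta_i$. By Lemma A1, no component in (G) contains three summits. So the order is at least $k/2-1\ge k/4$. The gates belonging to different components $O$ are disjoint.

A saddle keeps half its depth under a small change of $\ell$, so finitely many forms suffice. Choose $s=cr$ small, and raise each $b$ slightly to make $b-a$ a multiple of $s$. One more selection of a fixed proportion of the total order ends the proof. Q.E.D.

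**2. Ridges.** Let $R\ge10r$, with $hR^2\le cr$ and $E^{100R}$ compact. Take a cubic lattice of mesh $R/\sqrt n$. Each gate has its image in some $B(\xi,R)$, with $\xi$ in the lattice. Assign it to the component $\Omega$ of $F^{-1}(B(\xi,10R))$ that contains it.

These sets $\Omega$ lie in $E^{30R}\cap\{\rho\le30R\}$, and each point belongs to at most $C$ of them. In each $\Omega$ choose a closed disc $Q$ whose interior contains $\Omega\cap F^{-1}(\overline B(\xi,9R))$.

Order the gates of $\Omega$ by decreasing $b$, hence also by decreasing $a$, and list their summits in that order. Call a summit of the $i$-th gate *new* if it cannot be joined to an earlier summit in $Q\cap\{\ell>b_i\}$. *The number of new summits is at least the total order.*

To see this, build up a set in stages. At stage $i$, first add the summits of the $i$-th gate, together with a joining path for each one that is not new. Only new summits can increase the number of components. The set obtained so far misses $G_i^-$ and $\{\ell<a_i\}$. By Lemma 1(b), the pits can be joined to $\partial Q$ in $\{\ell<a_i\}$. So by (G), adding $G_i^+$ next lowers the number of components by at least the order of the gate. This proves the claim.

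From each new summit, Lemma 1(b) gives a path on which $\ell>b_i+2s$. Stop it when its image reaches $\partial B(\xi,5R)$, and call it a *ridge*. Altogether there are at least $c\,W(r,E)$ ridges. By the definition of new summits:

(R) *Points $p,p'$ on different ridges of the same $\Omega$ cannot be joined by a path of diameter at most $R$ on which $\ell\ge\min(\ell(p),\ell(p'))-s$.*

In particular, the ridges of $\Omega$ are at mutual distances at least $s$.

**3. A polynomial bound.** Let $\delta$ be a small absolute constant. Take $R=r/\delta$, and rescale so that $R=1$.

In each $\Omega$, a fixed proportion of the ridges start in one ball $B(\xi',\delta)$ and end in one ball $B(\xi'',\delta)$, where $|\xi'-\xi|\le1$ and $|\xi''-\xi|=5$. Consider the components of $F^{-1}(B(\xi',2\delta))$ that contain these starting points, and those of $F^{-1}(B(\xi'',2\delta))$ that contain these end points. Let $\nu$ be their number. Each contains a $d$-ball of radius $\delta$, so
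$$\sum_\Omega\nu\le C\,N(r,E^{30R}).$$

In each of these components, join the starting or end points by a tree. Shorten each ridge to an arc that joins two trees, one of each kind, and meets the trees only at its ends. By planarity, at most $3\nu$ pairs of trees are joined. We claim that each pair is joined by at most $C$ arcs.

Set
$$\varphi(y)=\log|y-\xi'|+\log|y-\xi''|+|y-\xi|^2 .$$
Then ${\rm tr}_2D^2\varphi\ge4$. For $\delta$ small, $\varphi<0$ within $4\delta$ of $\xi'$ and $\xi''$. Each arc contains a point $p$ with $\varphi(p)>0$.

Let $\sigma=\min(\delta,s/3)$. Apply Lemma 1(a) to $\varphi-\frac12|y-F(p)|^2$ on the component of $F^{-1}(B(F(p),\sigma))$ that contains $p$. We reach a point where $\varphi$ has increased by at least $\sigma^2/4$, along a path of diameter at most $2\sigma$. Repeat this. After at most $C$ steps we have left $B(\xi,10)$, without meeting the trees. Each step meets at most one arc.

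So each arc has an escape path that meets at most $C$ arcs. If a pair of trees were joined by more than $2(2C+1)$ arcs, we could select three of them, none met by the escape path of another. With the two trees they form a theta curve. One of the three lies inside the Jordan curve that contains the other two, and that curve bounds a disc in $\Omega$. Its escape path could then not leave $\Omega$. This proves the claim.

Therefore $W(r,E)\le C\,N(r,E^{Cr})$. If $\rho(p)>r$, the ball $D(p,r/2)$ lies in a chart, so it contains at most $C$ points at mutual distances at least $r/10$. Hence
$$N(r/10,E)\le C\,N(r/2,E^{Cr}).$$
We iterate this up to a fixed small scale. The enlargements of $E$ form a geometric series. So there is an exponent $e$ such that, for every compact $E$ and $r$ small,
$$W(r,E)\le C_E\,r^{-e}.\tag{E3}$$

**4. Lowering the exponent.** Now take $R=r^{2/3}$, with $r$ small. We cover $E^{30R}\cap\{\rho\le30R\}$ by *cells*.

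Cover the part where $\rho\le s$ by $W(s,E^{30R})$ balls of radius $s/10$, which are cells.

For $t=2^js$, with $j\ge1$ and $t\le60R$, cover the part where $t/2<\rho\le t$ by at most $W(t,E^{30R})$ balls of radius $t/10$ centered in it. Each lies in a chart of radius $t/2$. Cover it by $C(t/\sigma)^2$ cells that are graphs over squares of side $\sigma=s^{2/3}t^{1/3}/100$. On such a cell, $\ell$ differs from an affine function of $x$ by at most $\sigma^{3/2}t^{-1/2}<s/2$.

By (R), a cell meets at most one ridge of each $\Omega$. If it meets one, it is contained in $\Omega$. So it meets at most $C$ ridges in all. On the other hand, the cells that meet a given ridge have total diameter at least $4R$. Thus
$$R\,W(r,E)\le C\sum_{t=2^js\le60R}t\,(t/r)^{2/3}\,W(t,E^{30R}),$$
where $j\ge0$. With (E3) this gives
$$W(r,E)\le C_E|\log r|\,\big(r^{\frac13-e}+r^{-\frac29-\frac{2e}3}\big).$$
So if (E3) holds for all compact sets with some $e\ge\frac34$, it also holds with $e-\frac1{40}$. Finitely many repetitions prove Proposition 3. Q.E.D.

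## V. Proof of Theorem 1.

We may assume that $F$ is admissible. The case $h=0$ is covered, since Lemma 2 then gives $H=0$.

Let $Z=\{\rho=0\}$ and $\Sigma'=\Sigma\setminus Z$. By Proposition 3, $Z$ has zero length for $d$. So $Z$ is totally disconnected and separates no domain of $\Sigma$, and $F(Z)$ has zero length. For the metric induced on $\Sigma'$, summation over dyadic scales gives
$${\rm Area}\big(E\cap\{0<\rho\le r\}\big)\le C_E\,r^{5/4}.$$

(1) Let $\chi_r=\min(1,\max(0,\rho/r-1))$. Then $\int_{E\cap\Sigma'}|\nabla\chi_r|\le C_E\,r^{1/4}$. Testing $\Delta F=H$ against $\zeta\chi_r$ and letting $r\to0$, we get
$$\int_{\Sigma'}\nabla F\cdot\nabla\zeta=-\int_{\Sigma'}H\zeta.\tag{E4}$$
This holds for every bounded $\zeta$, compactly supported in $\Sigma$, that is locally Lipschitz on $\Sigma'$ with integrable gradient.

Fix $p\in Z$ and set $u=|F-F(p)|$. Let $\Omega_t$ be the component of $\{u<t\}$ that contains $p$, and fix $t_0$ small. By (E4), the image of $\Omega_{t_0}\cap\Sigma'$ is a varifold of mean curvature at most $h$ in $B(F(p),t_0)$. The monotonicity formula ([Si], §17) gives
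$${\rm Area}\big(\Omega_{t_0}\cap\Sigma'\cap\{u<t\}\big)\le C_p\,t^2.\tag{E5}$$

(2) Isothermal coordinates make $\Sigma'$ a connected planar Riemann surface. By Koebe's theorem it has a conformal embedding $\Phi$ into the Riemann sphere. Let $l(t)$ be the spherical length of $\Phi(\Omega_{t_0}\cap\Sigma'\cap\{u=t\})$. The coarea formula, the Cauchy–Schwarz inequality and (E5) give
$$\int_{r^2}^r l(t)\,\frac{dt}t\le C_p\,|\log r|^{1/2}.$$
So there are $t\to0$, outside the null set $u(Z)$, with $l(t)\to0$.

By Lemma 1(c), $\partial\Omega_t$ is connected. Taking Jordan curves in $\Omega_t$ close to its boundary, we obtain curves $\Gamma\subset\Sigma'$ around $p$ that shrink to $p$, with ${\rm diam}\,\Phi(\Gamma)\to0$.

The two components of $\Sigma'\setminus\Gamma$ go to different sides of $\Phi(\Gamma)$. The outer one contains a fixed open set, so the inner one goes to the small side. Hence $\Phi$ extends continuously to $Z$. Two nested curves $\Gamma$ separate $\Phi(p)$ from the image of any other given point, so the extension is injective. By invariance of domain, it is a homeomorphism of $\Sigma$ onto a plane domain.

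(3) The map $f=F\circ\Phi^{-1}$ is continuous. Off $\Phi(Z)$ it is conformal, and its energy is finite on compact subsets of $\Phi(\Sigma)$.

Each component $f_j$ maps $\Phi(Z)$ to a null set. So locally there are 1-Lipschitz functions $\psi_k$, tending to the identity, such that $\psi_k\circ f_j$ is locally constant near $\Phi(Z)$. It follows that $f\in W^{1,2}_{loc}$, with $\nabla f=0$ almost everywhere on $\Phi(Z)$. By (E4),
$$\Delta f=\tfrac12H|\nabla f|^2$$
weakly in all of $\Phi(\Sigma)$.

In the plane, a continuous $W^{1,2}$ solution of $|\Delta f|\le C|\nabla f|^2$ is of class $\mathcal C^1$ [T], and therefore $W^{2,q}_{loc}$. Then $|\Delta f|\le C|\nabla f|$ locally. A nonconstant solution of this inequality has isolated zeros of $df$ [H-W]. Finally, the changes between such local coordinates are conformal or anticonformal off a discrete set, hence everywhere. Q.E.D.

**Remarks.** 1) Suppose that $h=0$ and that $F$ is the inclusion of a continuous graph. Then $x\circ f$ is an injective planar harmonic map, so it has no critical point, by Lewy's theorem. Thus Theorem 1 contains the two-dimensional theorem of [D].

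2) In higher dimensions the conclusion fails even for Lipschitz graphs, as the four-dimensional cone of Lawson and Osserman shows [L-O].

## VI. Almost complex manifolds.

Let $(M,J)$ be a smooth almost complex manifold.

**Theorem 2.** *Let $F:\Sigma\to M$ be light. Then $F$ is $J$-holomorphic for some complex structure on $\Sigma$ if and only if no locally defined strictly $J$-plurisubharmonic $\mathcal C^2$ function has a local maximum along $F$.*

**Proof.** The condition is clearly necessary. For the converse, embed a small open subset of $M$ in $\mathbf R^n$, isometrically for a $J$-invariant metric. The Levi form of $\varphi|_M$ on a unit vector $X$ is
$$D^2\varphi(X,X)+D^2\varphi(JX,JX)+O(|\nabla\varphi|).$$
So for $h$ large, barriers are strictly $J$-plurisubharmonic, and Theorem 1 applies.

Suppose that at an immersed point the tangent plane is not complex. Take coordinates $z=x+iy$ centered there, with $J(0)$ standard and the tangent plane contained in $\{y=0\}$. Then $2|y|^2-|x|^2$ is strictly $J$-plurisubharmonic near $0$ and has a local maximum along $F$, which is excluded.

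So $F$ is conformal with complex tangent planes. The branch points are isolated, so locally exactly one orientation makes $F$ $J$-holomorphic. Q.E.D.

A set is *pluripolar* if it lies in the $-\infty$ set of an upper semicontinuous $J$-plurisubharmonic function $u\not\equiv-\infty$, defined on a domain of $M$.

**Theorem 3.** *Let $M$ have real dimension 4, and let $F:\Sigma\to M$ be continuous and injective. The following are equivalent:*

*(a) $F$ is $J$-holomorphic for some complex structure on $\Sigma$.*

*(b) Outside a closed discrete set, every point of $\Sigma$ has a neighborhood with pluripolar image.*

**Proof.** Embedded $J$-holomorphic discs are locally pluripolar ([Ro], Proposition 1), so (a) implies (b). For the converse we check the condition of Theorem 2. The argument adapts Shcherbina's homological argument [Sh], with Morse theory in place of polynomial hulls.

Suppose that a strictly $J$-plurisubharmonic function $\varphi$ has a local maximum along $F$ at $p$. We can make the maximum strict. Take coordinates centered at $F(p)$, with $J(0)$ standard. The function $-\log|\log|z||$ is $J$-plurisubharmonic near $0$ ([Ro], Part II). Adding a small multiple of it moves the maximum to a nearby point. So we may assume that $p$ is not exceptional.

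We may also take $\varphi$ to be a quadratic polynomial vanishing at $F(p)=0$. If $d\varphi(0)=0$, replace $\varphi$ by $\varphi(\cdot+a)$, with $a$ small and $\varphi(a)>0$. The new maximum is positive, so it is not a critical value. Make the maximum strict again.

We can now choose real coordinates in which $F(p)=0$ and $\varphi=x_4$. Let $B$ be a small ball about $0$ on which $x_4$ and $|x|^2$ are strictly $J$-plurisubharmonic. Let $u$ be $-\infty$ on the image of a neighborhood of $p$. By [H-L-P], near $\overline B$ the function $u$ is a decreasing limit of smooth strictly $J$-plurisubharmonic functions $u_j$, which we may take negative. They are subsolutions of a fixed elliptic operator, the trace of the Levi form, so they are bounded in $W^{1,1}_{loc}$.

Take a small closed disc $Q$ about $p$ with $F(Q)\subset\frac12B\cap\{u=-\infty,\ x_4\le0\}$. For some $c>0$ we have $x_4\le-4c$ on $\partial Q$. Close up $F|_Q$ by a cone in $\frac12B\cap\{x_4\le-4c\}$, to get a 2-cycle $Y$.

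In $B(0,c)$, the cycle $Y$ is a nonempty, relatively closed, oriented topological surface. By Alexander duality, some polygonal 1-cycle $\gamma$ in $B(0,c)\setminus Y$ has linking number 1 with $Y$. By the $W^{1,1}$ bound and Fubini's theorem, there is a constant $C_0$ such that each $u_j$ is at least $-C_0$ on some small translate $\gamma_j$ of $\gamma$.

Let $v=x_4+cu_j/C_0$. Then $v>-2c$ on $\gamma_j$. For $j$ large, $v\le-4c$ on $Y$, by Dini's theorem. Add to $v$ a convex increasing function of $|x|^2$ that vanishes on $\frac12B$, and perturb slightly, to obtain a strictly $J$-plurisubharmonic Morse exhaustion $w$ of $B$.

The critical points of $w$ have index at most 2, because every real hyperplane contains a complex line. Let $t$ be a regular value near $-3c$. Then $H_3(B,\{w<t\})=0$, and so $H_2(\{w<t\})=0$. Thus $Y$ bounds in $\{w<t\}$, which misses $\gamma_j$. This contradicts the linking. Q.E.D.

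The restriction on the dimension is necessary, since $\mathbf R^2\times\{0\}$ is pluripolar in $\mathbf C^3$.

## Appendix. Two Lemmas in Plane Topology.

**Lemma A1.** *In the plane, let $\pi_1,\pi_2,\pi_3$ be paths from a point $o$, and let $\tau_i,\beta_i$ be paths starting at the end of $\pi_i$. Assume that:*

- *$\tau_i\cup\beta_i$ misses $\pi_j\cup\tau_j\cup\beta_j$ for $i\ne j$;*
- *the far ends of the $\tau_i$ lie on no $\pi_j$ or $\beta_j$, and those of the $\beta_i$ lie on no $\pi_j$ or $\tau_j$.*

*Set $\alpha_{ij}=(\pi_i\tau_i)^{-1}\pi_j\tau_j$ and $\beta_{ij}=(\pi_i\beta_i)^{-1}\pi_j\beta_j$. Then one of the pairs $(\alpha_{12},\beta_{13})$, $(\alpha_{13},\beta_{12})$ has odd intersection number.*

**Lemma A2.** *Let $T_\ell$, $\ell\in S^2$, be nonempty subsets of a circle, with $T_\ell\cap T_{-\ell}=\emptyset$. Assume that $\{\ell:p\in T_\ell\}$ is open for every $p$. Then for some $\ell$, two points of $T_\ell$ separate two points of $T_{-\ell}$.*

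**Proof of Lemma A1.** This is a form of van Kampen's parity argument. After a small perturbation, the paths are polygonal and in general position, and the $\pi_i$ leave $o$ at angles of $120^\circ$. Let $m_{ij}$ be the number of intersections of $\pi_i\tau_i$ with the translate of $\pi_j\beta_j$ by a small generic vector $v$. Modulo 2, the two intersection numbers add up to $\sum_{i\ne j}m_{ij}$.

For $i\ne j$, only $\pi_i$ and $\pi_j+v$ meet. A crossing of $\pi_i$ and $\pi_j$ away from $o$ counts in both $m_{ij}$ and $m_{ji}$. Near $o$ there is a contribution to $m_{ij}$ exactly when $v$ lies in the cone spanned by $e_i$ and $-e_j$, where $e_i$ is the initial direction of $\pi_i$. These six cones tile the plane. So the sum is odd. Q.E.D.

**Proof of Lemma A2.** Suppose not. Choose a finite partition of unity $(\chi_j)$ on $S^2$, and points $p_j$ with $p_j\in T_\ell$ for all $\ell\in{\rm supp}\,\chi_j$.

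Given $\ell$, remove from the circle the points $p_j$ with $\ell\in{\rm supp}\,\chi_j$. Then $T_{-\ell}$ lies in a single component. The complement $I_\ell$ of this component is a closed arc or a point, and $I_\ell\cap I_{-\ell}=\emptyset$.

Let $f(\ell)$ be the barycenter in $I_\ell$ of the $p_j$, with weights $\chi_j(\ell)$. The map $f$ is continuous, since a point of $T_{-\ell}$ remains in $T_{-\ell'}$ for $\ell'$ near $\ell$. It satisfies $f(\ell)\ne f(-\ell)$ for all $\ell$, which contradicts the Borsuk–Ulam theorem. Q.E.D.
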